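\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assertion}{Assertion}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{example}{Example}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Hq}{\mathbf{H}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reach}{\rightsquigarrow}

\title{Contact structures on circle bundles\\ over manifolds of higher dimension}
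\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This article determines which circle bundles over a closed oriented manifold of
dimension at least four carry a contact structure transverse to the fibres, and
which contact structures can be put in that position. Over a surface both
questions were answered by E.~\textsc{Giroux} \cite{Gi} (see also \cite{ST,Ho}),
and the answers have since been extended to Seifert $3$-manifolds \cite{LM,Ma}.
In higher dimensions the general results known to us concern structures invariant
under a circle action. W.~\textsc{Boothby} and H.-C.~\textsc{Wang} \cite{BW} show
that an invariant transverse contact structure exists exactly when the Euler class
is represented by a symplectic form, and F.~\textsc{Ding} and H.~\textsc{Geiges}
\cite{DG} describe all invariant structures. We make no invariance assumption.

\smallskip

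Let $\pi\colon V\to B$ be a bundle of oriented circles over a closed, connected,
oriented manifold of dimension $2n$. All hyperplane fields are cooriented. A
\emph{connection} is a hyperplane field positively transverse to the fibres. A
\emph{contact connection} is a connection $\ker\alpha$ for which
$\alpha\wedge(d\alpha)^n$ is a volume form; it is \emph{positive} if this form
gives the orientation of $V$. When $n=1$, Giroux proves that a positive contact
connection exists if and only if the Euler number $e$ of the bundle satisfies
\[
e\le-\chi(B)\quad\text{if }\chi(B)\le0,\qquad\qquad
e<0\quad\text{if }\chi(B)>0 .
\]
He also proves that a contact structure is isotopic to a connection if and only if
it is universally tight and has negative twisting number. We show that all
restrictions of this kind are peculiar to surfaces. From now on $n\ge2$.

In Part~1 we prove that $V$ carries a positive contact connection if and only if
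the oriented bundle $\pi^*TB$ has a complex structure
(Theorem~\ref{t:existence}). Thus every circle bundle over an almost complex base
carries one. Together with Giroux's inequality, this solves the existence problem
in all dimensions. The main step is an approximation theorem
(Theorem~\ref{t:density}): in dimension at least four, a $1$-form $\alpha$ such
that $\alpha\wedge d\alpha$ has no zero can be moved by an isotopy uniformly close
to any nonsingular $1$-form homotopic to it.

In Part~2 we show that a contact structure, tight or not, is isotopic to a
connection as soon as it is homotopic to one as a hyperplane field
(Theorem~\ref{t:recognition}). In dimension five this comes down to one cohomology
class and one congruence (Theorem~\ref{t:five}). For instance, every contact
structure on $\Sp^5$ can be made transverse to the Hopf fibres. We also find all
the $C^0$-limits of contact structures (Corollary~\ref{c:closure}).

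In Part~3 we identify the space of contact connections with the homotopy fibre of
the inclusion of contact structures into hyperplane fields, and we classify the
overtwisted ones up to deformation through contact connections
(Theorem~\ref{t:space}).

In Part~4 we prescribe exactly the restriction of a contact form to the fibres
(Theorem~\ref{t:exact}). This settles the existence and the recognition of contact
structures tangent to the fibres. The main theorem of each part holds for the
orbits of any nonsingular vector field.

\smallskip

The method has the following sources. The basic move is a version of the twist of
J.~\textsc{Nash} \cite{Na}. Adding one monomial $\rho\,dt$ at a time is also the
way in which M.~\textsc{Gromov} induces forms and contact structures by maps of
positive codimension \cite[\S3.4]{Gr}, \cite[Chapter~16]{EM}. What is specific
here is that the move is carried out by diffeomorphisms. It was suggested by the
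controllability theorem of A.~\textsc{Agrachev} and M.~\textsc{Caponigro}
\cite{AC}. The nearest flexibility results deal with a single submanifold:
tangent and transverse knots in \cite{MP}, transverse embeddings in \cite{CP}.
Here all the fibres have to be moved at once. We also use an observation of
D.~\textsc{McDuff} on convex integration \cite{Mc}, the theorem of
M.~S.~\textsc{Borman}, Y.~\textsc{Eliashberg} and E.~\textsc{Murphy} \cite{BEM},
and, in dimension five, an index argument modelled on those of
M.~\textsc{Atiyah} \cite{At}.

\section{Existence of contact connections}

\subsection{How to lose contact with Milnor--Wood}

Throughout, $M$ is a closed connected manifold with an auxiliary metric,
$\|\cdot\|$ is the uniform norm, and $I=[0,1]$. Objects are smooth unless stated
otherwise, and \emph{nonsingular} means nowhere zero. Given a nonsingular vector
field $Z$, we say that $\xi=\ker\alpha$ is \emph{transverse to} $Z$ if
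$\alpha(Z)>0$. Such a field projects isomorphically onto $TM/\R Z$. If it is a
contact structure, the symplectic form $d\alpha|_\xi$ therefore determines a
homotopy class of complex structures on $TM/\R Z$, which we call the
\emph{induced class}.

\begin{theorem}\label{t:existence}
Let $n\ge2$.

\textup{\textbf{a)}} An oriented circle bundle $\pi\colon V\to B$ over a closed,
connected, oriented $2n$-manifold carries a positive contact connection if and
only if $\pi^*TB$ admits a complex structure compatible with its orientation.

\textup{\textbf{b)}} More generally, let $Z$ be a nonsingular vector field on a
closed connected manifold $M$ of dimension $2n+1$. Every homotopy class of complex
structures on $TM/\R Z$ is induced by a contact structure transverse to $Z$, which
can be chosen overtwisted.
\end{theorem}

\begin{remarks}
a) The condition holds for every Euler class when $B$ is almost complex. So
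$\Sp^6\times\Sp^1$ has a contact connection, although $\Sp^6$ has no symplectic
form.

b) The condition is strictly weaker than the existence of an almost complex
structure on $B$, and it can depend on the bundle. For $k\ge4$, the manifold
$B=\Sp^2\times\Sp^{2k}$ is not almost complex \cite{DS}, so $B\times\Sp^1$ has no
contact connection. On the other hand, $\pi^*TB$ is trivial for the Hopf bundle
$\Sp^3\times\Sp^{2k}\to B$, which therefore has one.
\end{remarks}

Call a $1$-form $\alpha$ \emph{nowhere integrable} if $\alpha\wedge d\alpha$ has no
zero. Contact forms are examples. The whole article rests on the following
statement, in which $k=0$ is allowed.

\begin{theorem}\label{t:density}
Let $M$ be a closed manifold of dimension $m\ge4$ and let $\beta_{p,s}$,
$(p,s)\in I^k\times I$, be a smooth family of nonsingular $1$-forms on $M$. Assume
that each $\beta_{p,0}$ is nowhere integrable and that $\beta_{p,s}=\beta_{p,0}$
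for $p$ near $\partial I^k$. For every $\eps>0$ there is a smooth family of
diffeomorphisms $\phi_{p,s}$ of $M$ such that:
\begin{itemize}
\item $\phi_{p,s}=\id$ if $s=0$ or $p\in\partial I^k$;
\item $\phi_{p,s}$ moves every point by less than $\eps$;
\item $\|\phi_{p,s}^*\beta_{p,0}-\beta_{p,s}\|<\eps$ for all $(p,s)$.
\end{itemize}
\end{theorem}

We prove Theorem~\ref{t:density} in Sections C and D, and
Theorem~\ref{t:existence} in Section E.

\subsection{Two known \emph{h}-principles}

A torsion-free covariant derivative identifies the $1$-jet of a $1$-form at $x$
with a pair $(\beta,\Theta)\in T^*_xM\times(T^*_xM)^{\otimes2}$. The exterior
derivative is the image $\omega(\Theta)$ of $\Theta$ under the wedge product. A
\emph{principal subspace} is an affine space of the form
\[
\{(\beta,\Theta+\tau\otimes\gamma)\mid\gamma\in T^*_xM\},\qquad\tau\ne0 .
\]
A set $\mathcal R$ of jets is \emph{ample} if, for every principal subspace $A$,
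each path component of $\mathcal R\cap A$ has convex hull $A$; the intersection may
be empty. We use Gromov's convex integration theorem in its parametric, relative
and $C^0$-dense form \cite[\S2.4]{Gr}, \cite[Chapter~18]{EM}.

\begin{itemize}
\item[(G)] \emph{Let $\mathcal R$ be open and ample, $P$ a cube and $Q$ a union of
faces of $P$. Let $(\beta,\Theta)$ be a family of sections of $\mathcal R$
parametrized by $P$, with $\Theta=\nabla\beta$ for parameters near $Q$. Then
$\beta$ is a uniform limit of families of $1$-forms whose $1$-jets lie in
$\mathcal R$ and which equal $\beta$ near $Q$.}
\end{itemize}

An \emph{almost contact structure} is a hyperplane field with a conformal
symplectic structure or, equivalently up to homotopy, a complex structure. The
second result is \cite[Theorem~1.2]{BEM}.

\begin{itemize}
\item[(BEM)] \emph{On a closed connected manifold, the inclusion of overtwisted
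contact structures into almost contact structures is bijective on path components.
It is a weak homotopy equivalence between the subspaces of structures for which a
given embedded disc is an overtwisted disc with a prescribed contact germ.}
\end{itemize}

The latter theorem controls the hyperplane field only up to homotopy. It holds in
dimension three, where Theorem~\ref{t:existence} is false.

\subsection{The twist}

Let $P$ be a cube, possibly a point, and $Q\subset P$ a closed subset. In this
section and the next, forms, functions and diffeomorphisms come in smooth families
parametrized by $P$. The parameter is left out of the notation, $d$ acts along $M$,
and norms are uniform on $P\times M$.

Let $U\subset M$ be a chart, regarded as an open subset of $\R^m$, with coordinates
$x=(y,t)\in\R^{m-1}\times\R$. The level sets of $t$ are called \emph{slices}. We
write $O(\delta)$ for an expression
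\[
\delta\,F(x,t/\delta^2,\delta),
\]
where $F$ is smooth on $P\times U\times(\R/2\pi\Z)\times[0,\delta_0]$ and vanishes
outside a compact subset of $(P\setminus Q)\times U$. Such an expression and its
first derivatives along the slices are bounded by a constant times $\delta$.

\begin{lemma}\label{l:twist}
Let $\rho$ be a function with compact support in $(P\setminus Q)\times U$, and
$\alpha$ a $1$-form such that $\alpha\wedge d\alpha\wedge dt$ has no zero on this
support. For small $\delta>0$ there are diffeomorphisms $\phi_\delta$ of $M$,
isotopic to the identity and supported in a fixed compact subset of
$(P\setminus Q)\times U$, such that
\[
\phi_\delta=\id+O(\delta),\qquad \det D\phi_\delta=1+O(\delta),\qquad
\phi_\delta^*\alpha=\alpha+\rho\,dt+O(\delta).
\]
\end{lemma}

\begin{proof}
Let $\Omega\subset(P\setminus Q)\times U$ be the open set where
$\alpha\wedge d\alpha\wedge dt\ne0$. On $\Omega$, the intersection
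$K=\ker\alpha\cap\ker dt$ is a vector bundle and $d\alpha|_K$ has no zero. Cover
the support of $\rho$ by open sets $\Omega_1,\dots,\Omega_N\subset\Omega$ carrying
sections $A_l,B_l$ of $K$ with $d\alpha(A_l,B_l)=1$. Choose functions $h_l$ with
compact support in $\Omega_l$ such that $\sum h_l^2=1$ on the support of $\rho$.
Put
\[
a_l=h_lA_l,\qquad b_l=\tfrac2l\,\rho\,h_lB_l,\qquad
u(x,\tau)=\sum_{l=1}^N\bigl(a_l(x)\cos l\tau+b_l(x)\sin l\tau\bigr).
\]
Both $u$ and $\dot u=\partial_\tau u$ take their values in $K$.

Write $\alpha=\sum\alpha_j\,dx_j$ and consider the bilinear form
$L(v,v')=\sum_{i,j}\partial_i\alpha_j\,v_iv'_j$. It satisfies
$L(v,v')-L(v',v)=d\alpha(v,v')$. By orthogonality of the trigonometric functions,
\[
\frac1{2\pi}\int_0^{2\pi}L(u,\dot u)\,d\tau
=\sum_l\frac l2\,\bigl(L(a_l,b_l)-L(b_l,a_l)\bigr)
=\sum_l\frac l2\,d\alpha(a_l,b_l)=\rho .
\]
Choose a vector field $R$ on $\Omega$ with $\alpha(R)=1$ and $dt(R)=0$. The vector
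field
\[
w(x,\tau)=\Bigl(\int_0^\tau\bigl(\rho-L(u,\dot u)\bigr)\,d\tau'\Bigr)R(x)
\]
is then $2\pi$-periodic in $\tau$. Like $u$, it is supported in a compact subset of
$\Omega$ and tangent to the slices. Extend $u$ and $w$ by zero to $\R^m$ and set
\[
\phi_\delta(x)=x+\delta\,u(x,t/\delta^2)+\delta^2\,w(x,t/\delta^2).
\]

This map preserves $t$. On each slice the phase $t/\delta^2$ is constant, so the
restriction of $\phi_\delta$ to the slice is $C^1$-close to the identity, uniformly
in the slice and in the parameter. For small $\delta$ it is thus a diffeomorphism
of $\R^{m-1}$. The matrix $D\phi_\delta$ is block triangular, with determinant
$1+O(\delta)$. Hence $\phi_\delta$ is a diffeomorphism of $\R^m$ with compact
support in $U$, and it extends to $M$. The same reasoning applies to
$(1-r)\,\id+r\phi_\delta$, $r\in I$, and gives an isotopy to the identity.

Finally, the chain rule and Taylor's formula with integral remainder give
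\begin{align*}
D\phi_\delta&=\id+(\delta^{-1}\dot u+\dot w)\otimes dt+O(\delta),\\
\alpha_{\phi_\delta(x)}&=\alpha_x+\delta\,L(u,\cdot)+\delta\,O(\delta).
\end{align*}
Composing these two expressions, we obtain
\[
\phi_\delta^*\alpha=\alpha+
\bigl(\delta^{-1}\alpha(\dot u)+L(u,\dot u)+\alpha(\dot w)\bigr)\,dt+O(\delta).
\]
Since $\alpha(\dot u)=0$ and $\alpha(\dot w)=\rho-L(u,\dot u)$, the coefficient of
$dt$ is $\rho$.
\end{proof}

\begin{remark}
The hypothesis says that $\alpha$ is nowhere integrable on the slices. This is
impossible when the slices are surfaces, and it is here that the argument excludes
dimension three.
\end{remark}

\subsection{Chains of twists}

We assume $m\ge4$. For two families of $1$-forms, write $\alpha\reach\beta$ if, for
every $\eps>0$, there is a family of diffeomorphisms $\phi$ which is the identity
for parameters near $Q$, moves points by less than $\eps$, and satisfies
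$\|\phi^*\alpha-\beta\|<\eps$.

This relation is transitive. Indeed, suppose that $\alpha\reach\beta\reach\gamma$.
First choose $\psi$ with $\psi^*\beta$ close to $\gamma$. We have
\[
\|(\phi\circ\psi)^*\alpha-\gamma\|\le
\|D\psi\|\,\|\phi^*\alpha-\beta\|+\|\psi^*\beta-\gamma\|,
\]
and $\phi$, being chosen after $\psi$, can make the first term as small as we wish.

\begin{lemma}\label{l:local}
Every family $\alpha$ of nowhere integrable forms has a $C^1$-neighbourhood
$\mathcal U$ such that $\beta\reach\beta'$ whenever $\beta,\beta'\in\mathcal U$
agree near $Q$.
\end{lemma}

\begin{proof}
The covectors whose wedge product with a given nonzero $3$-form vanishes form a
subspace of dimension at most $3$. As $m\ge4$, the complement of this subspace
contains a basis. So, near any point of $P\times M$, there are coordinates
$t_1,\dots,t_m$ on $M$ such that $\alpha\wedge d\alpha\wedge dt_j\ne0$ for every
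$j$. We can therefore fix finitely many charts $(U_i;t_{i1},\dots,t_{im})$ and a
partition of unity $(h_i)$ on $P\times M$, where $h_i$ has compact support in
$P\times U_i$, such that
\begin{equation}\label{e:open}
\alpha\wedge d\alpha\wedge dt_{ij}\ne0\quad
\text{on the support of $h_i$, for all $i,j$.}
\end{equation}

Write $h_i(\beta'-\beta)=\sum_j\rho_{ij}\,dt_{ij}$. The function $\rho_{ij}$ is
supported in the support of $h_i$ and vanishes for parameters near $Q$. Go from
$\beta$ to $\beta'$ by adding the terms $\rho_{ij}\,dt_{ij}$ one after another. The
intermediate families lie at $C^1$-distance at most $C\|\beta'-\beta\|_{C^1}$ from
$\beta$, where $C$ depends only on the charts and on the $h_i$. If $\mathcal U$ is
small enough, they all satisfy \eqref{e:open}. Lemma~\ref{l:twist} then applies to
each step, and transitivity gives $\beta\reach\beta'$.
\end{proof}

The next lemma is the kind of observation by which McDuff \cite{Mc} obtains the
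\emph{h}-principle for even contact structures.

\begin{lemma}\label{l:ample}
The set $\mathcal R=\{(\beta,\Theta)\mid\beta\wedge\omega(\Theta)\ne0\}$ is open
and ample.
\end{lemma}

\begin{proof}
Openness is clear. In a principal subspace, the complement of $\mathcal R$ is given
by the equation
\[
\beta\wedge\omega(\Theta)+\beta\wedge\tau\wedge\gamma=0
\]
in the unknown $\gamma$. If $\beta\wedge\tau=0$, this complement is empty or is the
whole subspace. Otherwise it is empty or is an affine plane parallel to the span of
$\beta$ and $\tau$. Such a plane has codimension $m-2\ge2$, so its complement is
connected and has the whole subspace as convex hull.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:density}]
Take $P=I^k\times I$ and $Q=(\partial I^k\times I)\cup(I^k\times\{0\})$. After a
reparametrization of $s$ which changes $\beta$ by less than $\eps/3$, we may assume
that $\beta_{p,s}=\beta_{p,0}$ near $Q$.

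Define automorphisms $G_{p,s}$ of $T^*M$ by the linear differential equation
\[
\partial_sG_{p,s}(\gamma)=
\frac{\langle\beta_{p,s},G_{p,s}(\gamma)\rangle}{|\beta_{p,s}|^2}\,
\partial_s\beta_{p,s},\qquad G_{p,0}=\id .
\]
By uniqueness of solutions, $G_{p,s}(\beta_{p,0})=\beta_{p,s}$, and $G_{p,s}=\id$
near $Q$. Put $\Theta_{p,s}=(G_{p,s}\otimes G_{p,s})\nabla\beta_{p,0}$. Then
$\Theta=\nabla\beta$ near $Q$, and
\[
\beta_{p,s}\wedge\omega(\Theta_{p,s})
=(\Lambda^3G_{p,s})(\beta_{p,0}\wedge d\beta_{p,0})\ne0 .
\]
By Lemma~\ref{l:ample} and (G), there is a family $\gamma$ of nowhere integrable
forms, equal to $\beta$ near $Q$, with $\|\gamma-\beta\|<\eps/3$.

For $r\in I$, let $\gamma^r$ be the family $\gamma^r_{p,s}=\gamma_{p,rs}$. These
families are nowhere integrable, they all agree near $Q$, and they vary
continuously with $r$ in the $C^1$ topology. By Lemma~\ref{l:local} and
compactness, there is a subdivision $0=r_0<\dots<r_q=1$ such that
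$\gamma^{r_{i-1}}\reach\gamma^{r_i}$ for each $i$. Hence $\gamma^0\reach\gamma$.
Since $\gamma^0_{p,s}=\beta_{p,0}$, the diffeomorphisms which realize this relation
with precision $\eps/3$ have the required properties.
\end{proof}

\subsection{From complex structures to contact connections}

We prove Theorem~\ref{t:existence}, starting with b). Choose a hyperplane field
$\eta$ transverse to $Z$ and carry the given complex structure $J$ from $TM/\R Z$
to $\eta$. By (BEM), there is a smooth path $(\ker\beta_s,J_s)$ of almost contact
structures which begins at an overtwisted contact structure and ends at
$(\eta,J)$. Choose a path of vector fields $\nu_s$ with $\beta_s(\nu_s)>0$ and
$\nu_1=Z$.

Apply Theorem~\ref{t:density} with $k=0$ and put $\alpha_s=\phi_s^*\beta_0$. These
are overtwisted contact forms. For small $\eps$ they satisfy $\alpha_s(\nu_s)>0$,
so $\ker\alpha_1$ is transverse to $Z$. The bundle $TM/\R\nu_s$ over $M\times I$
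now has two complex structures: one given by $J_s$ and one compatible with
$d\alpha_s|_{\ker\alpha_s}$. They are homotopic over $M\times\{0\}$, hence over
$M\times\{1\}$. Thus $\ker\alpha_1$ induces the class of $J$.

For a), let $Z$ direct the fibres, so that $TV/\R Z=\pi^*TB$. A contact connection
is positive exactly when its induced class is compatible with the orientation of
$\pi^*TB$. The condition is therefore necessary, and b) shows that it is
sufficient. \qed

\subsection{Bases of dimension four}\label{s:four}

Over a $4$-manifold the criterion leads to a congruence, in which the Euler class
of the bundle does not appear. We write $\sigma$ for the signature.

\begin{proposition}\label{p:four}
Let $\dim B=4$. If $V$ carries a positive contact connection, then
\[
\chi(B)+\sigma(B)\equiv0\pmod4 .
\]
The converse holds, for every bundle $V$, if the intersection form of $B$ is
indefinite or if $b_1(B)=0$.
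\end{proposition}

We use the mod $2$ index of \cite{AS}. For a real skew-adjoint elliptic operator on
a closed manifold, the parity of the dimension of the kernel depends only on the
homotopy class of the symbol. It is given by an additive function of the symbol
class in $KR^{-1}$, the topological index, which satisfies excision.

Let $E$ be an oriented Euclidean space of dimension four. The identity and the
orthogonal complex structures compatible with the orientation span a copy
$\Hq(E)\subset\operatorname{End}E$ of the quaternions, normed so that
$|qv|=|q|\,|v|$. For $v\in E$, the map $m_v\colon\Hq(E)\to E$, $q\mapsto qv$, is
$|v|$ times an isometry.

Now let $\eta$ be a hyperplane field with unit normal $\nu$ on a closed oriented
Riemannian $5$-manifold; it inherits an orientation. On the bundle
$\eta\oplus\Hq(\eta)$, consider the endomorphisms
\[
c(r\nu+v)=\begin{pmatrix}r&m_v\\ m_v^*&-r\end{pmatrix},\qquad r\in\R,\ v\in\eta .
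\]
They are symmetric, with square $r^2+|v|^2$. Hence there is a real skew-adjoint
elliptic operator $\mathcal D$ of order one with symbol $c$. Set
\[
\kappa(\eta)=\dim\ker\mathcal D\pmod2 .
\]
This number depends only on the homotopy class of $\eta$.

\begin{lemma}\label{l:kappa}
\textup{\textbf{a)}} If $\eta$ has a complex structure compatible with its
orientation, then $\kappa(\eta)=0$.

\textup{\textbf{b)}} If $\eta$ is a connection on $V\to B$, then
$\kappa(\eta)\equiv\frac12\bigl(\chi(B)+\sigma(B)\bigr)\pmod2$.
\end{lemma}

\begin{proof}
a) We may take the complex structure $J$ to be orthogonal. It is then a section of
$\Hq(\eta)$ and acts orthogonally on $\eta\oplus\Hq(\eta)$ by
$(a,q)\mapsto(Ja,Jq)$. This action commutes with $c$. The operator
$\frac12(\mathcal D-J\mathcal DJ)$ is skew-adjoint, has symbol $c$ and commutes
with $J$. Its kernel has even real dimension.

b) All connections are homotopic. We may therefore choose a free circle action
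along the fibres and take $\eta$ invariant. Choose an invariant metric for which
the fibres have constant length and are orthogonal to $\eta$, and make
$\mathcal D$ invariant by averaging. Nontrivial irreducible real representations of
the circle have dimension two, so only the invariant part of $\ker\mathcal D$
contributes to $\kappa(\eta)$.

On invariant sections, $\mathcal D$ is a skew-adjoint operator on
$TB\oplus\Hq(TB)$ with symbol $c(v)$, $v\in TB$. If $A$ is an operator with symbol
$m_v$, this is also the symbol of
$\bigl(\begin{smallmatrix}0&A\\-A^*&0\end{smallmatrix}\bigr)$. So $\kappa(\eta)$ is
the parity of the index of $A$. Identify $\Hq(TB)$ with the sum of the bundles of
$0$-forms and self-dual $2$-forms. Up to a constant factor on each summand, $m_v$
is the symbol of $(f,\omega)\mapsto df+d^*\omega$. By Hodge theory the index of
this operator is $1+b_2^+-b_1=\frac12(\chi+\sigma)$.
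\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:four}]
Necessity follows from Lemma~\ref{l:kappa}. For the converse, by
Theorem~\ref{t:existence}, it suffices to recall the classical reason why $B$ is
almost complex. By Wu's criterion \cite{HH}, we need a characteristic vector of the
intersection form with square $2\chi+3\sigma$. The congruence says that this number
lies in $\sigma+8\Z$.

An odd indefinite form can be written
$\langle1\rangle\oplus\langle-1\rangle\oplus\cdots$ in a diagonal basis, and the
vector $(2a+1,2a-1,1,\dots,1)$ has square $\sigma+8a$. An even indefinite form has
$\sigma\in8\Z$ and a hyperbolic summand, in which $(2,2a)$ has square $8a$.

If $b_1=0$, the congruence says that $b=b_2^+$ is odd. The only remaining case is
then that of a positive definite form, which is diagonal by Donaldson's theorem
\cite{Do}. The vector with $(b+1)/2$ entries equal to $3$ and the others equal to
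$1$ has square $5b+4=2\chi+3\sigma$.
\end{proof}

\section{Recognition of contact connections}

\subsection{How to do without the twisting number}

In dimension three, tightness and the twisting number decide whether a contact
structure is isotopic to a connection \cite[Theorem~2.3]{Gi}, \cite{Ma}. In higher
dimensions no contact invariant is involved.

\begin{theorem}\label{t:recognition}
Let $Z$ be a nonsingular vector field on a closed manifold $M$ of dimension
$2n+1\ge5$. A contact structure $\xi$ on $M$ is isotopic to one transverse to $Z$
if and only if it is homotopic, through hyperplane fields, to a field transverse to
$Z$. The isotopy can then be chosen arbitrarily $C^0$-small.
\end{theorem}

\begin{proof}
An isotopy gives a homotopy. Conversely, let $\beta_s$ be a smooth path of
nonsingular forms with $\ker\beta_0=\xi$ and $\beta_1(Z)>0$. Apply
Theorem~\ref{t:density} with $\eps\|Z\|<\min\beta_1(Z)$. Then
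$(\phi_1^*\beta_0)(Z)>0$.
\end{proof}

The only property of transversality used here is that it is $C^0$-open.
Theorem~\ref{t:density} has in fact the following consequence.

\begin{corollary}\label{c:closure}
Let $M$ be closed, of dimension $2n+1\ge5$. In the space of continuous hyperplane
fields with the $C^0$ topology:

\textup{\textbf{a)}} the closure of the isotopy class of any contact structure is
its entire homotopy class;

\textup{\textbf{b)}} the closure of the set of contact structures consists of all
fields which admit a complex structure, and each of these is a limit of overtwisted
structures.
\end{corollary}

\begin{proof}
Homotopy classes are open and closed, and smooth fields are dense in them. So a)
follows from Theorem~\ref{t:density}. The existence of a complex structure depends
only on the homotopy class, and b) follows from a) and (BEM).
\end{proof}

\begin{remark}
In dimension three, contact structures $C^0$-close to a taut foliation are tight,
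and the foliation of $\Sp^2\times\Sp^1$ by spheres is not a limit of contact
structures \cite{ET}. By Corollary~\ref{c:closure}, in higher dimensions every
cooriented codimension one foliation with a leafwise almost complex structure is a
$C^0$-limit of overtwisted structures. The approximations studied in
\cite{BM,CG,GY} also control $d\alpha$, and they can be obstructed.
F.~\textsc{Gironella} and S.~\textsc{Yu} \cite{GY} show that the product symplectic
foliation of $\Sp^2\times\T^2\times\Sp^1$ has no $C^1$-approximation in their tame
or strict sense. It is nevertheless a $C^0$-limit of contact structures.
\end{remark}

\subsection{The case of dimension five}

Let $\dim B=4$. Hyperplane fields on $V$ are sections of an oriented
$\Sp^4$-bundle. We denote by $d(\xi)\in H^4(V;\Z)\cong H_1(V;\Z)$ the primary
obstruction to a homotopy between $\xi$ and a connection. Since the Euler class of
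$T\Sp^4$ is twice a generator, we have
\begin{equation}\label{e:euler}
2\,d(\xi)=\pm\bigl(e(\xi)-\pi^*e(TB)\bigr).
\end{equation}

\begin{theorem}\label{t:five}
A positive contact structure $\xi$ on $V$ is isotopic to a connection if and only
if
\[
d(\xi)=0\qquad\text{and}\qquad\chi(B)+\sigma(B)\equiv0\pmod4 .
\]
If $H_1(V;\Z)$ has no $2$-torsion, the first condition is equivalent to
$c_2(\xi)=\pi^*e(TB)$.
\end{theorem}

\begin{proof}
Necessity follows from the definition of $d(\xi)$ and from
Proposition~\ref{p:four}. The last sentence follows from \eqref{e:euler}.

For sufficiency, fix a hyperplane field $\zeta$ on $\R^5$ which is constant outside
a ball and represents the nonzero element of $\pi_5(\Sp^4)=\Z/2$. Any hyperplane
field $\eta$ on a closed connected oriented $5$-manifold can be deformed to equal
that constant field in an oriented chart. Let $\eta^\sharp$ be the result of
inserting $\zeta$ in this chart. By obstruction theory, a field whose primary
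difference with $\eta$ vanishes is homotopic to $\eta$ or to $\eta^\sharp$.

\begin{assertion}
We always have $\kappa(\eta^\sharp)\ne\kappa(\eta)$.
\end{assertion}

Indeed, take a metric which is Euclidean in the chart. The symbols attached to
$\eta$ and $\eta^\sharp$ in Section~\ref{s:four} agree outside a ball. Their
classes differ by the extension by zero of a compactly supported class on $T\R^5$
which depends only on $\zeta$. By additivity and excision,
$\kappa(\eta^\sharp)-\kappa(\eta)$ depends neither on the manifold nor on $\eta$.
If it were zero, $\kappa$ would be constant on $\Sp^5$, since $H^4(\Sp^5;\Z)=0$.
But the standard contact structure of $\Sp^5$ is a connection over $\CP^2$, and has
$\kappa=0$. With the opposite coorientation, and the same orientation of $\Sp^5$,
it is a connection over $\overline{\CP}{}^2$, and Lemma~\ref{l:kappa} gives
$\kappa=\frac12(3-1)=1$. This proves the assertion.

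Now assume the two conditions and let $\eta$ be a connection. The first shows that
$\xi$ is homotopic to $\eta$ or to $\eta^\sharp$. The second, with
Lemma~\ref{l:kappa}, gives $\kappa(\eta)=0=\kappa(\xi)$, which excludes
$\eta^\sharp$. Theorem~\ref{t:recognition} completes the proof.
\end{proof}

\subsection{An example}

Suppose that $\dim B=4$ and $H_1(V;\Z)=0$. Then $d(\xi)=0$ for every $\xi$, and
$b_1(B)=0$, so that $\chi+\sigma=2+2b_2^+$. If $b_2^+(B)$ is odd, \emph{every}
positive contact structure on $V$ is isotopic to a connection. If $b_2^+(B)$ is
even, none is.

In dimension five, reversing the coorientation of a contact structure reverses the
orientation that it defines. Hence every contact structure on $\Sp^5$ is isotopic
to one transverse to the Hopf fibres. This applies to the overtwisted structure and
to the infinitely many distinct Stein fillable structures of
I.~\textsc{Ustilovsky} \cite{Us}. On $\Sp^3$, by comparison, only one isotopy class
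of positive contact structures meets the set of connections of the Hopf fibration
\cite[Proposition~3.2]{Gi}.

\section{Classification of contact connections}

\subsection{How to count connections}

Let $Z$ be a nonsingular vector field on $M$. Denote by $\cH$ the space of
hyperplane fields, with the $C^\infty$ topology, and by $\cC$ the open subset of
contact structures. Let $\cH_Z$ be the contractible open subset of fields
transverse to $Z$, and put $\cC_Z=\cC\cap\cH_Z$. The space $\cE$ of paths in $\cH$
which start in $\cC$ and end in $\cH_Z$ is a model for the homotopy fibre of the
inclusion $\cC\to\cH$. It contains $\cC_Z$ as the set of constant paths.

\begin{theorem}\label{t:space}
Let $M$ be closed and connected, of dimension $2n+1\ge5$.

\textup{\textbf{a)}} The inclusion $\cC_Z\to\cE$ is a weak homotopy equivalence. In
other words, $\cC_Z\to\cC\to\cH$ is a homotopy fibre sequence.

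\textup{\textbf{b)}} The induced class gives a bijection between the path
components of $\cC_Z$ made of overtwisted structures and the homotopy classes of
complex structures on $TM/\R Z$.
\end{theorem}

The classification in b) is up to deformation through transverse structures. This
is strictly finer than isotopy, the relation used in \cite[Theorem~3.1]{Gi}.

\begin{example}
Consider the bundle $\T^5\to\T^4$. Up to homotopy, positive complex structures on
$\pi^*T\T^4$ are maps $\T^5\to\mathrm{SO}(4)/\mathrm U(2)=\Sp^2$. For $j\in\Z$,
compose a projection $\T^5\to\T^3$, a map $\T^3\to\Sp^3$ of degree one and a map
$\Sp^3\to\Sp^2$ of Hopf invariant $j$. The resulting maps are distinguished by the
Hopf invariants of their restrictions to $\T^3$. They all become null-homotopic in
$\mathrm{SO}(5)/\mathrm U(2)=\CP^3$, because $\pi_3(\CP^3)=0$. By (BEM) and Gray's
theorem, the corresponding overtwisted contact connections are all isotopic. Yet no
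two of them can be joined by a path of contact connections.
\end{example}

\subsection{Straightening paths}

We prove part a). It is enough to show that every map
$(I^k,\partial I^k)\to(\cE,\cC_Z)$, $k\ge0$, is homotopic as a map of pairs to a
map into $\cC_Z$. Using a collar of $\partial I^k$ and the openness of $\cC$ and
$\cH_Z$, we may assume that the map is given by a smooth family $\ker\beta_{p,s}$,
where the forms $\beta_{p,s}$ have length one and do not depend on $s$ for $p$ near
$\partial I^k$.

Apply Theorem~\ref{t:density} with $\eps<1$ and $\eps\|Z\|<\min\beta_{p,1}(Z)$, and
put $\alpha_{p,s}=\phi_{p,s}^*\beta_{p,0}$. The forms
\[
(1-r)\,\beta_{p,s}+r\,\alpha_{p,s},\qquad r\in I,
\]
are nonsingular. They equal $\beta_{p,0}$ if $s=0$ or $p\in\partial I^k$, and they
are positive on $Z$ if $s=1$. They thus deform our map within $\cE$, relative to
the boundary, into the map given by $\ker\alpha_{p,s}$.

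All the $\alpha_{p,s}$ are contact forms. Hence the paths
$s\mapsto\ker\alpha_{p,\,r+(1-r)s}$ belong to $\cE$ for every $r\in I$. They do not
vary for $p\in\partial I^k$, and for $r=1$ they are constant paths in $\cC_Z$. \qed

\subsection{Overtwisted connections}

We prove part b). Surjectivity is Theorem~\ref{t:existence}. Let
$\xi_0,\xi_1\in\cC_Z$ be overtwisted structures with the same induced class. There
is then a path $a$ of almost contact structures from $\xi_0$ to $\xi_1$ whose
hyperplanes remain transverse to $Z$. By (BEM), there is also a path $c$ from
$\xi_0$ to $\xi_1$ in $\cC$.

Consider the loop $a\cdot c^{-1}$ of almost contact structures, based at $\xi_0$.
Let $\Delta$ be a closed ball whose interior contains an overtwisted disc of
$\xi_0$. Restriction of almost contact structures to $\Delta$ is a Serre fibration.
Each component of its base has the homotopy type of
$\mathrm{SO}(2n+1)/\mathrm U(n)$, which is simply connected. So the loop is
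homotopic to one which is constant on $\Delta$. By the second half of (BEM), it is
then homotopic to a loop $\ell$ in $\cC$ based at $\xi_0$.

The path $\ell\cdot c$ lies in $\cC$ and is homotopic to $a$ with fixed endpoints.
Since the hyperplane fields of $a$ lie in $\cH_Z$, this homotopy is a path in $\cE$
from the constant path $\xi_0$ to the constant path $\xi_1$. By part a), $\xi_0$
and $\xi_1$ lie in the same component of $\cC_Z$. \qed

\section{Contact structures with prescribed tangencies}

\subsection{How to prescribe a contact form along the fibres}

Tangency to the fibres is not an open condition, so approximation alone cannot
achieve it. The error left by the twist can, however, be removed in the direction
of a given vector field.

\begin{theorem}\label{t:exact}
Let $Z$ be a nonsingular vector field on a closed manifold $M$ of dimension
$2n+1\ge5$. Let $\xi$ be a contact structure and $\beta$ a nonsingular $1$-form
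whose kernel is homotopic to $\xi$. For every $\eps>0$, there is a contact form
$\alpha$, with kernel isotopic to $\xi$, such that
\[
\alpha(Z)=\beta(Z)\qquad\text{and}\qquad\|\alpha-\beta\|<\eps .
\]
\end{theorem}

Say that a contact structure on $V$ is \emph{partitioned} by a closed hypersurface
$\Gamma\subset B$ if it is tangent to the fibres over $\Gamma$, transverse to all
the other fibres (with either sign), and transverse to $\pi^{-1}(\Gamma)$. Over a
surface this is \cite[Definition~4.3]{Gi}.

\begin{corollary}\label{c:tangent}
Let $\dim B=2n\ge4$.

\textup{\textbf{a)}} A contact structure on $V$ is isotopic to one tangent to the
fibres if and only if it is homotopic to a hyperplane field tangent to the fibres.

\textup{\textbf{b)}} The bundle $V$ carries a positive contact structure tangent to
the fibres if and only if $\pi^*TB$ is isomorphic, as a real bundle, to
$\R^2\oplus E$ for some complex bundle $E$.

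\textup{\textbf{c)}} Let $B_-\subset B$ be a compact submanifold of codimension
zero whose components all have Euler characteristic zero. Every contact connection
on $V$ is isotopic to a structure partitioned by $\partial B_-$.
\end{corollary}

Over a surface, the condition in b) says that the Euler number divides $\chi(B)$,
and Giroux finds a further constraint on its sign \cite[Corollary~3.4]{Gi}.
Likewise, over a surface of positive genus, a nonempty essential partitioning
multicurve is an isotopy invariant of the contact structure, and such a structure
is never isotopic to a connection \cite[Theorems~4.4 and~2.3]{Gi}. Part c) applies
to a tubular neighbourhood of any finite union of disjoint circles, so in higher
dimensions a single isotopy class admits many different partitions.

\subsection{An exact twist}

\begin{lemma}\label{l:exact}
Let $U$ be a chart with coordinates $(y,t)$ in which $Z=\partial_t$, and $\rho$ a
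function with compact support in $U$. Let $\alpha$ be a contact form on $M$, where
$\dim M=2n+1\ge5$, such that $\alpha\wedge dt$ has no zero on the support of
$\rho$. Then $\alpha+\rho\,dt$ is a uniform limit of contact forms $\alpha'$, with
kernels isotopic to $\ker\alpha$, which satisfy $\alpha'(Z)=\alpha(Z)+\rho$.
\end{lemma}

\begin{proof}
Where $\alpha\wedge dt\ne0$, the subspace $\ker\alpha\cap\ker dt$ of the symplectic
space $\ker\alpha$ has dimension $2n-1>n$. It is not isotropic, and so
$\alpha\wedge d\alpha\wedge dt\ne0$. Lemma~\ref{l:twist}, without parameters, gives
\[
\gamma=\phi_\delta^*\alpha=\alpha+\rho\,dt+O(\delta).
\]
The error $g=\gamma(Z)-\alpha(Z)-\rho$ is $O(\delta)$ and has compact support in
$U$. For $r\in I$, put $\gamma_r=\gamma-rg\,dt$. Then
\[
\gamma_r\wedge(d\gamma_r)^n=\gamma\wedge(d\gamma)^n
-r\,g\,dt\wedge(d\gamma)^n-nr\,\gamma\wedge dg\wedge dt\wedge(d\gamma)^{n-1}.
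\]

The first term on the right is $\phi_\delta^*(\alpha\wedge(d\alpha)^n)$. As
$\delta\to0$ it converges uniformly to $\alpha\wedge(d\alpha)^n$, because
$\phi_\delta\to\id$ and $\det D\phi_\delta\to1$. The other two terms contain the
factor $dt$, so they involve only $g$ and the restrictions of $\gamma$, $d\gamma$
and $dg$ to the slices. By the meaning of $O(\delta)$, the restrictions of $\gamma$
and $d\gamma$ are bounded, while $g$ and the restriction of $dg$ tend to zero.
These two terms therefore tend to zero uniformly.

For small $\delta$, all the $\gamma_r$ are thus contact forms. By Gray's theorem,
the kernel of $\alpha'=\gamma_1$ is isotopic to $\ker\gamma$, hence to
$\ker\alpha$. Moreover $\alpha'(Z)=\alpha(Z)+\rho$ and
$\alpha'=\alpha+\rho\,dt+O(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exact}]
Let $\Sigma$ be the compact set where $\beta(Z)=0$. At a point of $\Sigma$, the
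covector $\beta$ is nonzero and vanishes on $Z$. So $\beta\wedge dt\ne0$ there, in
any chart in which $Z=\partial_t$. Choose charts $U_1,\dots,U_N$ of this kind, with
last coordinates $t_i$, such that $\beta\wedge dt_i$ has no zero in $U_i$. Choose
them together with functions $h_i\colon M\to I$, compactly supported in $U_i$, so
that the sets $\{h_i=1\}$ cover an open neighbourhood $W$ of $\Sigma$.

Let $\mathcal A_i$ be the set of contact forms $\alpha$ whose kernel is isotopic to
$\xi$ and which satisfy $\alpha(Z)=\beta(Z)$ on $\bigcup_{j\le i}\{h_j=1\}$. We
show by induction that $\beta$ lies in the uniform closure of $\mathcal A_i$. For
$i=0$ this is Theorem~\ref{t:density}. If $\alpha\in\mathcal A_{i-1}$ is close
enough to $\beta$, then $\alpha\wedge dt_i$ has no zero on the support of $h_i$.
Apply Lemma~\ref{l:exact} with $\rho=h_i\,(\beta-\alpha)(Z)$. The resulting form
satisfies
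\[
(\alpha'-\beta)(Z)=(1-h_i)\,(\alpha-\beta)(Z),
\]
so it belongs to $\mathcal A_i$. It is as close as we wish to $\alpha+\rho\,dt_i$,
whose distance from $\beta$ is at most a fixed constant times $\|\alpha-\beta\|$.
This completes the induction.

Take $\alpha\in\mathcal A_N$ close to $\beta$. On the compact set $M\setminus W$,
the function $\beta(Z)$ is bounded away from zero. Hence the function $f$ which
equals $\beta(Z)/\alpha(Z)$ on $M\setminus\Sigma$ and $1$ on $W$ is well defined,
smooth and uniformly close to $1$. The contact form $f\alpha$ has the required
properties.
\end{proof}

\subsection{Tangent and partitioned structures}

We prove Corollary~\ref{c:tangent}. Let $Z$ direct the fibres.

a) The condition is clearly necessary. It is sufficient by Theorem~\ref{t:exact},
applied to a form $\beta$ with $\beta(Z)=0$.

b) Let $\xi$ be a contact structure containing $Z$, and $J$ a compatible complex
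structure. Write $\xi=\C Z\oplus E$. Then $\pi^*TB=TV/\R Z$ is the sum of $E$ and
of the two trivial lines spanned by $JZ$ and by a Reeb field. Conversely, an
isomorphism $\pi^*TB\cong\R^2\oplus E$ gives a splitting
$TV=\R Z\oplus\R X\oplus\R Y\oplus E$. The hyperplane field
$\R Z\oplus\R X\oplus E$ has a complex structure with $JZ=X$. Cooriented by one of
$\pm Y$, it is a positive almost contact structure. By (BEM) it is homotopic to a
positive contact structure, to which a) applies.

c) Put $\Gamma=\partial B_-$ and choose a function $u$ on $B$ with regular zero set
$\Gamma$ and with $B_-=\{u\le0\}$. The closed manifold $\Gamma$ has odd dimension,
so it has a nonsingular tangent vector field. Among nonsingular sections of
$TB|_\Gamma$, this field is homotopic to the outward normal of $B_-$. Since every
component of $B_-$ has Euler characteristic zero, Hopf's theorem extends it without
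zeros to $B_-$. Extend it arbitrarily to $B$ and let $\lambda$ be the dual
$1$-form.

Choose a $1$-form $\theta$ on $V$ with $\theta(Z)=1$, and set
\[
\beta_s=\bigl(1-s+s\,u\circ\pi\bigr)\,\theta+\pi^*\lambda,\qquad s\in I .
\]
These forms are nonsingular: over $B_-$ because $\lambda\ne0$, and elsewhere
because the coefficient of $\theta$ is positive. As $\ker\beta_0$ is a connection,
every contact connection is homotopic to $\ker\beta_1$. By Theorem~\ref{t:exact},
it is isotopic to a structure $\ker\alpha$ with $\alpha(Z)=u\circ\pi$ and $\alpha$
close to $\beta_1$. This structure is tangent to the fibres over $\Gamma$ and
transverse to the others. Finally, the restriction of $\beta_1$ to
$\pi^{-1}(\Gamma)$ is the pull-back of the nonsingular form $\lambda|_\Gamma$. The
restriction of $\alpha$ is therefore nonsingular too, which means that
$\ker\alpha$ is transverse to $\pi^{-1}(\Gamma)$. \qed

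\end{document}
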